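\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\oo}{\mathrm{o}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Universality for random principal submatrices]
{Bulk universality for random principal submatrices of deterministic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
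We show that the local eigenvalue statistics of the GOE can be produced by sampling alone. Let $A$ be a deterministic real symmetric matrix whose resolvent, at a fixed distance from the real axis, is spread out and has no block structure. We prove that the principal submatrix on a uniformly chosen positive fraction of the indices has $\Sine$ statistics at every fixed energy in the bulk. No element of $A$ is random and no Gaussian component is added. This gives bulk universality for random induced subgraphs of Paley graphs, for random subframes of real equiangular tight frames and for random submatrices of any Hadamard matrix. It also gives bulk universality for sample covariance matrices with dependent coordinates, assuming only that quadratic forms concentrate.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
How much must be assumed about a large symmetric matrix before its eigenvalues behave locally like those of a Gaussian ensemble? Johansson \cite{Jo} studied this question for the sum of a Hermitian Wigner matrix and an independent GUE matrix, and showed that two moments suffice in the bulk. His proof freezes the Wigner matrix and uses only a few values of its Stieltjes transform, far from the real axis. The Gaussian summand does the rest.

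The Gaussian summand was removed by comparison and relaxation methods, \cite{TV}, \cite{ESY}, \cite{LSY}. Bulk universality is known with $2+\epsilon$ moments \cite{Ag}, and the optimal moment condition at the edge was found in \cite{LY}. There are results for elements with decaying correlations \cite{EKS}, for very sparse graphs \cite{HK} and for random regular graphs \cite{HHW}, \cite{OA}. In these models the elements are themselves random, and the proofs perturb or resample them.

In this paper the elements are frozen and nothing is added to them. The only randomness is the choice of which indices to keep, so at most $N$ random bits are used for an $N\times N$ matrix. We prove that this gives GOE statistics, under two conditions which, like those in \cite{Jo}, are checked far from the real axis.

Two lines of work lead to this model. The first concerns structured matrices. Haikin, Zamir and Gavish \cite{HZG} observed numerically that random subsets of deterministic frames have the spectral behaviour of the Jacobi (MANOVA) ensemble. The limiting density of eigenvalues has been established for Hadamard matrices, Paley frames and more general projections, \cite{AF}, \cite{MMP}, \cite{Ku}. To our knowledge the local statistics have not been determined in any of these cases.

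The second concerns sample covariance matrices, since a Gram matrix of independent samples is a random principal submatrix of a larger one. The Marchenko--Pastur law needs only concentration of quadratic forms \cite{BZ}, and an averaged local law holds under a hypothesis of the same kind \cite{FMPW}. The bulk universality theorems that we know of, such as \cite{PY}, require independent coordinates, possibly after a linear map. We remove that requirement.

The proof has three parts. We first delete the indices one by one and follow the resolvent along characteristics, which gives a local law. The use of characteristics comes from \cite{HL}, \cite{SW}; a discrete flow for random graphs appears in \cite{HK}. We then show that the last $N^{c}$ deletions make the eigenvectors Gaussian. For Dyson Brownian motion this is the role of the eigenvector moment flow \cite{BY}. Here the noise is built from the eigenvectors themselves, and we use instead a closed system of inequalities for the norms of their Hermite tensors. This is the main new step. It shows that one further deletion acts like a step of the bead process \cite{NV}. Finally, an integration by parts in that step gives the loop equations, which determine the limit by a theorem of Bourgade and Huang \cite{BH}.

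\subsection{Results}
For a square matrix $M$, let $M_\oo$ be $M$ with its diagonal set to zero, and let $M^\sigma$ stand for either $M$ or its complex conjugate $\bar M$. The entrywise product is denoted by $\circ$ and the all-ones matrix by $J$. We put
\[
\|M\|_J=\min_{a\in\C}\|M-aJ\|,
\]
where $\|\cdot\|$ is the operator norm.

Let $A=A_N$ be deterministic real symmetric $N\times N$ matrices, with $\|A\|$ bounded by a power of $N$. Assume that their empirical spectral measures converge weakly to a probability measure $\mu$, and write $m_\mu(\omega)=\int(x-\omega)^{-1}d\mu(x)$ and $\cG(\omega)=(A-\omega)^{-1}$. We assume the following, uniformly for $\omega$ in each fixed compact subset of the upper half-plane $\C_+$.
\begin{itemize}
\item[(H1)] For every $\epsilon>0$ and all large $N$,
\[
\max_{i,k}|\cG_{ik}-\delta_{ik}N^{-1}\Tr\cG|\le N^{-1/2+\epsilon}.
\]
\item[(H2)] $\|(\cG\circ\cG^\sigma)_\oo\|_J\to0$ for both choices of $\sigma$.
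\end{itemize}
For $S\subseteq\{1,\dots,N\}$ let $A_S$ be the principal submatrix on $S$. We denote by $\Sine$ the bulk limit of the GOE eigenvalues, scaled to have density one.

\begin{theorem}\label{main}
Assume {\rm (H1)} and {\rm (H2)}. Let $S$ be a uniformly random set of size $n$, where $n/N\to p\in(0,1)$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A_S$. Let $E\in\R$ be such that
\begin{equation}\label{bulk}
E=\omega_0+\frac{1-p}{m_\mu(\omega_0)}\quad\text{for some }\omega_0\in\C_+,
\qquad\text{and put}\quad\rho=\frac{\im m_\mu(\omega_0)}{\pi p}.
\end{equation}
Then, for every continuous $\psi\ge0$ with compact support,
\begin{equation}\label{conv}
\lim_{N\to\infty}\E\Big[\exp\Big(-\sum_{a=1}^n\psi\big(n\rho(\lambda_a-E)\big)\Big)\Big]
=\E_{\Sine}\Big[\exp\Big(-\sum_a\psi(x_a)\Big)\Big].
\end{equation}
All correlation functions converge vaguely as well.
\end{theorem}

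The proof is given in section \ref{proofmain}. Equation (\ref{bulk}) is the subordination equation for the free compression of $\mu$, see \cite{NS}. It says that $E$ is in the bulk of the limiting spectrum, and $\rho$ is the density there. Some condition like (H2) is needed: if $A$ satisfies (H1), then so does $A\oplus A$, whose submatrices split into two blocks.

The next two theorems are proved in section \ref{appl}.

\begin{theorem}\label{struct}
Let $S$ be a uniformly random set of size $n$, with $n/N\to p\in(0,1)$. Then {\rm(\ref{conv})} holds in each of the following cases.
\begin{itemize}
\item[(i)] $A=(2B+I)/\sqrt N$, where $B$ is the adjacency matrix of the Paley graph of prime order $N\equiv1\pmod4$. Here $E^2<4p(1-p)$ and
\[
\rho=\frac{\sqrt{4p(1-p)-E^2}}{2\pi p(1-E^2)}.
\]
\item[(ii)] $A$ is $d/N$ times the Gram matrix of an equiangular tight frame of $N$ unit vectors in $\R^d$, where $d/N\to\theta\in(0,1)$.
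\item[(iii)] $A=H_0^TH_0/N$, where $H_0$ is obtained from an arbitrary $N\times N$ Hadamard matrix by keeping each row with probability $\theta\in(0,1)$, independently of each other and of $S$.
\end{itemize}
In {\rm(ii)} and {\rm(iii)}, $E_-<E<E_+$, where $E_\pm=(\sqrt{\theta(1-p)}\pm\sqrt{p(1-\theta)})^2$, and
\[
\rho=\frac{\sqrt{(E_+-E)(E-E_-)}}{2\pi pE(1-E)}.
\]
\end{theorem}

Now let $x=x^{(d)}$ be a random vector in $\R^d$ with $\E xx^T=\Sigma$. Assume that $\|\Sigma\|$ is bounded and that the empirical spectral measure of $\Sigma$ converges to a measure $H$. Assume also that, for all $q\ge2$, $\epsilon>0$ and all deterministic matrices $B$,
\begin{equation}\label{Q}
\E|x^TBx-\Tr B\Sigma|^q\le C_{q,\epsilon}\,d^{\epsilon}\|B\|_{\rm HS}^q .
\end{equation}
This holds for centred vectors that satisfy a Poincar\'e inequality with constant $d^{o(1)}$. Examples are centred Lipschitz images of Gaussian vectors and, by \cite{Kl}, all centred log-concave vectors with bounded covariance.

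\begin{theorem}\label{cov}
Let $x_1,\dots,x_n$ be independent copies of $x$, where $n/d\to\kappa\in(0,\infty)$, and let $\lambda_a$ be the eigenvalues of $d^{-1}\sum_ix_ix_i^T$. Let $E>0$ be such that
\begin{equation}\label{MP}
E=-\frac1m+\int\frac{t\,dH(t)}{1+\kappa tm}
\end{equation}
has a solution $m\in\C_+$. Then {\rm(\ref{conv})} holds with $\rho=\im m/\pi$, the sum being over all the $\lambda_a$.
\end{theorem}

\begin{remark}\rm
The proof of theorem \ref{main} also shows that the coordinates of the eigenvectors near $E$ are asymptotically Gaussian; see theorem \ref{gauss}. We do not treat the spectral edge or complex Hermitian matrices.
\end{remark}

\section{Bulk universality}

\subsection{The local law and the Gaussian approximation}
An event has \emph{overwhelming probability} if, for each $D$, its complement has probability at most $N^{-D}$ for large $N$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for each $\epsilon>0$ we have $|X|\le N^\epsilon Y$ with overwhelming probability. Apart from Gaussian factors, all the variables below are bounded by powers of $N$. The exceptional events can therefore be ignored in expectations.

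For $w\notin\R$ define
\[
G^S(w)=(A_S-E-w/n)^{-1},\quad P^S(w)=\im G^S(w),\quad s^S(w)=n^{-1}\Tr G^S(w).
\]

\begin{theorem}\label{local}
There are numbers $m_*=m_*(N)\to m_\mu(\omega_0)/p$ with the following property. Let $\delta>0$, and let $S$ be a uniformly random set of a given size, with $||S|-n|\le N^{1/10}$. Then, uniformly for $|w|\le N^{1/3}$ with $K=\im w\ge N^\delta$,
\begin{equation}\label{ll}
G^S_{ik}(w)-m_*\delta_{ik}\prec K^{-1/2},\qquad \|P^S(w)\circ P^S(w)\|_J\prec NK^{-5/4}.
\end{equation}
\end{theorem}

This is proved in section \ref{secloc}. We attach two kinds of random \emph{test vectors} $x\in\R^S$ to a set $S$, each with a variance parameter $\alpha$.
\begin{itemize}
\item An \emph{inner} test vector is $x=e_i$, with $i$ uniform in $S$. Here $\alpha=1$.
\item An \emph{outer} test vector is $x=y_i=(A_{li})_{l\in S}$, with $i$ uniform in the complement of $S$. Here $\alpha=|m_*|^{-2}$.
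\end{itemize}
For $i,k\notin S$, the inverse of the $\{i,k\}$ block of $G^{S\cup\{i,k\}}$ has entries $A_{ik}-(E+w/n)\delta_{ik}-y_i^TG^Sy_k$. Also $y_i^TG^Se_j=-G^{S\cup\{i\}}_{ij}/G^{S\cup\{i\}}_{ii}$. Apply (\ref{ll}) to $S$ and to these larger sets. For two test vectors $x,x'$ of the same kind and $j\in S$, we obtain
\begin{equation}\label{test}
x^TP^Sx-\alpha\im m_*\prec K^{-1/2},\quad x^TP^Sx'\prec K^{-1/2},\quad x^TG^Se_j\prec K^{-1/2}.
\end{equation}
In the last two bounds the two indices must be different. When they coincide the left sides are $\prec1$.

Let $u_a$ be real orthonormal eigenvectors of $A_S$, and put
\[
\nu_a=n(\lambda_a-E),\qquad \xi_a=\sqrt{n/\alpha}\;u_a^Tx .
\]
Then $s^S(w)=\sum_a(\nu_a-w)^{-1}$ and $x^TG^S(w)x=\alpha\sum_a\xi_a^2(\nu_a-w)^{-1}$. Let $\gamma_a$ be independent standard Gaussians, and let $\E_x$ be the average over $x$ with $S$ fixed. The following approximation theorem is the heart of the paper.

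\begin{theorem}\label{gauss}
Let $S$ be uniformly random of size $n$ or $n-1$, and let $x$ be an inner or outer test vector. Fix $q_0\ge1$, and put $\delta=10^{-4}/q_0$ and $\cI=\{a\,;\,|\nu_a|\le N^\delta\}$. For $q\le q_0$ and large $N$,
\[
\E\sum_{a_1,\dots,a_q\in\cI}\big|\E_x[\xi_{a_1}\cdots\xi_{a_q}]-\E[\gamma_{a_1}\cdots\gamma_{a_q}]\big|\le N^{-1/1000}.
\]
\end{theorem}

Its proof is deferred to section \ref{proofgauss}.

\subsection{Proof of bulk universality}\label{proofmain}
A Nevanlinna function is a holomorphic function on $\C_+$ with non-negative imaginary part. We extend it by $s(\bar w)=\overline{s(w)}$. Its representing measure is the vague limit of $\pi^{-1}\im s(x+\ii y)\,dx$ as $y\downarrow0$. Bourgade and Huang proved that the bulk loop equations characterize the $\mathrm{Sine}_\beta$ process for rational $\beta$. We use the case $\beta=1$ in the following form.

\begin{theorem}[\cite{BH}, section 1]\label{BHthm}
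Let $s$ be a random Nevanlinna function whose representing measure is a sum of unit point masses. Suppose that $\E|s(w)-\ii\pi|^{2q}\le C_q(\im w)^{-q}$ for all $q\ge1$ and $\im w\ge1$. Suppose also that, for all $k\ge0$ and $w,w_1,\dots,w_k\notin\R$,
\begin{align}\label{loop}
&\E\Big[\big(s'(w)+s(w)^2+\pi^2\big)\prod_{j=1}^ks(w_j)\Big]\notag\\
&\qquad+2\sum_{j=1}^k\E\Big[\partial_{w_j}\frac{s(w_j)-s(w)}{w_j-w}\prod_{l\ne j}s(w_l)\Big]=0 .
\end{align}
Then the representing measure is the $\Sine$ process.
\end{theorem}

Let $S$ be uniform of size $n$, let $i$ be uniform in $S$, and put $S^-=S\setminus\{i\}$. Given $S$, the vector $e_i$ is an inner test vector. Given $S^-$, the vector $y_i$ is an outer one. Write $s=s^S$, $s_-=s^{S^-}$ and
\[
r(w)=G^S_{ii}(w),\qquad g(w)=-\frac1{r(w)}=E+\frac wn-A_{ii}+y_i^TG^{S^-}(w)y_i .
\]
These are Nevanlinna functions. Cramer's rule and interlacing give
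\begin{equation}\label{cramer}
s=s_--g'/g=s_-+r'/r,\qquad |s-s_-|\le\pi/|\im w| .
\end{equation}
In this section $\alpha=|m_*|^{-2}$ and $\beta=-2\alpha\re m_*$, so that $\alpha m_*+\beta=-1/m_*$. Define
\[
X_1=r-s,\qquad X_2=g-\alpha s_--\beta .
\]
Their Gaussian counterparts are
\[
\hat X_1(w)=\sum_a\frac{\gamma_a^2-1}{\nu_a-w},\qquad \hat X_2(w)=\alpha\sum_a\frac{\gamma_a^2-1}{\nu^-_a-w},
\]
where $\nu_a^-$ are the rescaled eigenvalues of $A_{S^-}$. Let $\E_1$ and $\E_2$ be the conditional expectations given $S$ and $S^-$.

\begin{lemma}\label{match}
Let $F$ be a polynomial in the values of a function at finitely many fixed non-real points. Then $\E\,|\E_kF(X_k)-\E_kF(\hat X_k)|\to0$ for $k=1,2$.
\end{lemma}

\begin{proof}
We treat $k=2$; the other case is the same with inner test vectors. By the Schwarz--Pick lemma, a Nevanlinna function satisfies
\begin{equation}\label{pick}
|f(w)|\le C_wK|f(\ii K)|,\qquad K\ge1 .
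\end{equation}
Taking $K$ to be an arbitrarily small power of $N$ and using (\ref{ll}), we see that $s_-$, $X_2$ and $\hat X_2$ are $\prec1$ at each fixed point.

Take $\delta$ and $\cI$ from theorem \ref{gauss}, for the set $S^-$ and $q_0=2\deg F$. Put $w_0=\ii N^{\delta/2}$ and $f_w(\nu)=(\nu-w)^{-1}-(\nu-w_0)^{-1}$. By (\ref{ll}), $X_2(w_0)\prec N^{-\delta/4}$. The same bound holds for $\hat X_2(w_0)$, whose conditional variance is $\prec N^{-\delta/2}$. For $|\nu|>N^\delta$ we have $|f_w(\nu)|\le CN^{-\delta/2}\im(\nu-\ii N^\delta)^{-1}$. Hence, by (\ref{ll}) and (\ref{test}),
\[
X_2(w)=\alpha\sum_{a\in\cI}(\xi_a^2-1)f_w(\nu_a^-)+O_\prec(N^{-\delta/4}),
\]
and $\hat X_2(w)$ has the same expression with $\gamma_a$ in place of $\xi_a$. Here $f_w$ is bounded and $\sum_{a\in\cI}f_w(\nu_a^-)\prec1$. Expand $F$ and apply theorem \ref{gauss}.
\end{proof}

\begin{lemma}\label{moments}
For each $q\ge1$ and each fixed $w$ with $y=\im w\ge1$,
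\[
\limsup_{N\to\infty}\E|s(w)-m_*|^{2q}\le C_qy^{-q}.
\]
All moments of $s$, $s_-$, $r$ and $g$ are bounded, locally uniformly in $\C\setminus\R$.
\end{lemma}

\begin{proof}
Since $\sum_a|\nu_a-w|^{-2}=\im s/y$, hypercontractivity and lemma \ref{match} give
\begin{equation}\label{hyper}
\E_1|X_1|^{2q}\le C_q(\im s/y)^q+o(1),\qquad \E_2|X_2|^{2q}\le C_q(\im s_-/y)^q+o(1),
\end{equation}
where the errors tend to zero in $L^1$. Put $X_3=g-\alpha s-\beta=X_2+O(1/y)$. The identity $rg=-1$ reads
\[
\alpha(s-m_*)(s-\bar m_*)=-X_1(\alpha s+\beta)-sX_3-X_1X_3 .
\]
As $\im s\ge0$, we have $|s-\bar m_*|\ge c(1+|s|)$. Therefore, using (\ref{cramer}),
\[
|s-m_*|\le C\Big(|X_1|+|X_3|+\frac{|X_1|^2}{1+|s|}+\frac{|X_3|^2}{1+|s_-|}\Big).
\]
By (\ref{hyper}), $\E|s-m_*|^{2q}\le C_qy^{-q}(1+\E|s-m_*|^q)+o(1)$. Young's inequality gives the first claim. The second follows from (\ref{cramer}), (\ref{hyper}) and (\ref{pick}).
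\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $\hat g=\alpha s_-+\beta+\hat X_2=\beta+\alpha\sum_a\gamma_a^2/(\nu_a^--w)$. By lemma \ref{moments}, along a subsequence $(s_-,g,r,s)$ and $(s_-,\hat g)$ converge in law as holomorphic functions. The limits have all moments, and the limits of $g$ and $r$ still satisfy $rg=-1$ and (\ref{cramer}).

The limits of $(s_-,g)$ and $(s_-,\hat g)$ have the same law. Indeed, by lemma \ref{match} the limits of $X_2$ and $\hat X_2$ have the same conditional moments given $s_-$. These moments determine the conditional law, because $\E_2|\hat X_2|^{2q}\le(Cq)^{2q}(\im s_-/\im w)^q$.

Fix $w$ and consider the derivation
\[
\mathsf D=\sum_a\frac{\gamma_a}{\nu_a^--w}\,\frac{\partial}{\partial\gamma_a}.
\]
For non-real $v\ne w$ it satisfies
\begin{equation}\label{der}
\mathsf D\hat g(v)=2\,\frac{\hat g(v)-\hat g(w)}{v-w},\qquad \mathsf D\hat g(w)=2\hat g'(w),\qquad\mathsf Ds_-=0 .
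\end{equation}
Gaussian integration by parts gives $\E[\mathsf DF]=\E[\alpha^{-1}\hat X_2(w)F]$. Let $F$ be a smooth compactly supported function of finitely many values of $\hat g$, $\hat g'$ and $s_-$. Then this identity passes to the limit. From now on we work with the limiting functions, and $\mathsf D$ is the derivation defined by (\ref{der}) with $g$ in place of $\hat g$. Thus
\begin{equation}\label{stein}
\E[\mathsf DF]=\E\big[\big(\alpha^{-1}(g(w)-\beta)-s_-(w)\big)F\big].
\end{equation}
We may take $F=r(w)\prod_js(w_j)$ here. To see this, multiply $F$ by a smooth cutoff at level $R$ in the values of $g$, $g'$, $r$ and $s_-$ that occur. Every resulting term is dominated by a polynomial in variables having all moments, so we can let $R\to\infty$.

From (\ref{cramer}) and (\ref{der}),
\[
\mathsf Dr(w)=2r'(w),\qquad r(w)\,\mathsf Ds(v)=2\,\partial_v\frac{r(v)-r(w)}{v-w},
\]
and
\[
\big(\alpha^{-1}(g-\beta)-s_-\big)r=-|m_*|^2+2(\re m_*)r-sr+r' .
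\]
So (\ref{stein}) becomes
\begin{align*}
&\E\Big[\big(r'+sr-2(\re m_*)r+|m_*|^2\big)(w)\prod_js(w_j)\Big]\\
&\qquad+2\sum_j\E\Big[\partial_{w_j}\frac{r(w_j)-r(w)}{w_j-w}\prod_{l\ne j}s(w_l)\Big]=0 .
\end{align*}
This is affine in $r$. Since $\E_1r=s$ for every $N$, we may replace $r$ by $s$. The function $\rho^{-1}(s(w/\rho)-\re m_*)$ then satisfies (\ref{loop}), and it obeys the moment bound of theorem \ref{BHthm} by lemma \ref{moments} and (\ref{pick}). Its representing measure is the limit of $\sum_a\delta_{\rho\nu_a}$. Hence every subsequential limit of this point process is $\Sine$, which proves (\ref{conv}). The number of points in a bounded interval is at most $C\im s(\ii)$, so all its moments are bounded. The correlation functions therefore converge too.
\end{proof}

\subsection{Proof of the approximation theorem}\label{proofgauss}
Fix $q\ge1$ and $0<\delta\le1/(100q)$. Given a test vector $x$, put
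\[
\zeta=x+\ii\sqrt{\alpha/n}\;\gamma,
\]
where $\gamma$ is an independent standard Gaussian vector. The average $\E_\zeta\,\zeta^{\otimes q}$ is a real tensor, the $q$th Hermite tensor of $x$. With the Euclidean norm on tensors, we will prove
\begin{equation}\label{goal}
\E\,\big\|\E_\zeta\big(P^S(\ii N^\delta)^{1/2}\zeta\big)^{\otimes q}\big\|^2\le N^{-1/300}.
\end{equation}

This implies theorem \ref{gauss}. On the span of the $u_a$ with $a\in\cI$ we have $P^S(\ii N^\delta)\ge nN^{-\delta}/2$. Hence the numbers
\[
h_{a_1\dots a_q}=\E_\zeta\prod_{l=1}^q(\xi_{a_l}+\ii\gamma_{a_l}),\qquad a_l\in\cI,
\]
satisfy $\E\sum h^2\le CN^{q\delta-1/300}$. If $\gamma'$ is a copy of $\gamma$, all moments of $\ii\gamma+\gamma'$ vanish. So the moments of $\xi$ are those of $(\xi+\ii\gamma)+\gamma'$. Expanding, each difference in theorem \ref{gauss} is a sum of boundedly many of the $h$'s of orders $1,\dots,q$. Finally $|\cI|\le CN^\delta$ with overwhelming probability, by (\ref{ll}).

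We turn to (\ref{goal}). Let $L=\lceil N^{1/(100q)}\rceil$. Realize $S$ as the last set in a chain $S_0\supset S_1\supset\dots\supset S_L=S$, where $S_0$ is uniform and one uniformly chosen index is deleted at each step. Write $G_t$ and $P_t$ for $G^{S_t}$ and $P^{S_t}$, extended by zero to $S_0$. We now attach the test vectors to $S_0$, independently of the deletions. Their law changes by $O(L/N)$ in total variation, so by (\ref{test}) the left side of (\ref{goal}) changes by $O_\prec(L/N)$.

Let $\zeta'$ be an independent copy of $\zeta$ given $S_0$. For $0\le l\le q/2$ and $\mathbf w\in\C_+^q$ define
\[
\Psi_{l,t}(\mathbf w)=\E\Big[\prod_{a=1}^l\big(\zeta^TP_t(w_a)\zeta\big)\big(\zeta'^TP_t(w_{l+a})\zeta'\big)\prod_{b=2l+1}^q\zeta^TP_t(w_b)\zeta'\Big].
\]
We call the first $2l$ factors \emph{closed} and the others \emph{open}. The function $\Psi_{l,t}$ is harmonic in each variable. Consider the real tensors
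\[
\cV_{l,t}=\E_\zeta\Big[\prod_{a=1}^l\zeta^TP_t(v_a)\zeta\;\bigotimes_{b=l+1}^{q-l}P_t(v_b)^{1/2}\zeta\Big].
\]
For any choice of the points $v_a$, the number $\E\|\cV_{l,t}\|^2$ is a value of $\Psi_{l,t}$. In particular, (\ref{goal}) concerns a value of $\Psi_{0,L}$.

Put $K_t=N^\delta+(L-t)\im(-1/m_*)$, and fix $C_1\ge1+|\re m_*|/\im m_*$. For bounded integers $h\ge0$ define the convex sets
\[
\Omega_h(t)=\{w\,;\,2^{-h}K_t\le\im w\le2^hN^{1/4},\ |\re w|\le2^hC_1\im w\}.
\]
Let $\cN_l^{h}$ be the supremum of $|\Psi_{l,t}(\mathbf w)|$ over $0\le t\le L$ and $\mathbf w\in\Omega_h(t)^q$, with $\cN^h_l=0$ for $l>q/2$. By (\ref{test}) and Gaussian concentration, every factor is $\prec1$, so $\cN_l^h\prec1$.

At $t=0$ all heights are at least $cL$, and every factor is $\prec L^{-1/2}$ unless $x$ and $x'$ have the same index. For the closed factors this holds because $x^TP_0x$ and $\alpha\gamma^TP_0\gamma/n$ both equal $\alpha\im m_*+O_\prec(L^{-1/2})$. Hence
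\begin{equation}\label{init}
\Psi_{l,0}\prec L^{-q/2}+N^{-1}\le2N^{-1/200}\qquad\text{on }\Omega_h(0)^q .
\end{equation}

\begin{lemma}\label{step}
Let $\mathbf w\in\Omega_{h+1}(t+1)^q$, and write $K=K_t$ and $\cN_l=\cN_l^{h+3}$. Let $\mathbf w-1/m_*$ denote the shift of every coordinate by $-1/m_*$. Then
\begin{align*}
&\Psi_{l,t+1}(\mathbf w)-\Psi_{l,t}(\mathbf w-1/m_*)\\
&\qquad\prec K^{-1}\sum_{l'+l''<2l}\sqrt{\cN_{l'}\cN_{l''}}+K^{-5/4}\cN_l+K^{-2}\cN_{l+1}+N^{-1/8}.
\end{align*}
\end{lemma}

Let us first finish the proof. Put $\vartheta=N^{-\delta/8}$ and $\cN^h=\max_l\vartheta^l\cN_l^h$. If $w\in\Omega_h(t)$, then $w-(t-t')/m_*\in\Omega_{h+1}(t')$ for all $t'\le t$. We can therefore sum the lemma along these paths, back to time zero. We have $\sum_tK_t^{-1}\le C\log N$, $\sum_tK_t^{-5/4}\le CN^{-\delta/4}$ and $\sum_tK_t^{-2}\le CN^{-\delta}$. Together with (\ref{init}) this gives
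\[
\cN^h\prec N^{-1/200}+\big(\vartheta^{1/2}+N^{-\delta/4}+\vartheta^{-1}N^{-\delta}\big)\cN^{h+3}.
\]
The coefficient is at most $3N^{-\delta/16}$. Iterating a bounded number of times and using $\cN^h\prec1$, we get $\cN^0\prec N^{-1/200}$. This proves (\ref{goal}).

\begin{proof}[Proof of lemma \ref{step}]
Write $G=G_t$ and $P=P_t$. Let $j$ be the index deleted from $S_t$, and let $\E_j$ be the average over $j$. The Schur complement formula gives
\[
P_{t+1}=P-\im\frac{Ge_je_j^TG}{G_{jj}} .
\]
Insert this in each factor of $\Psi_{l,t+1}$ and expand. The terms are indexed by the set $T$ of factors in which the second part is chosen.

\emph{The transport term.} When $|T|=1$, write $1/G_{jj}=|S_t|/(nm_*)+\varepsilon_j$, where $\varepsilon_j\prec K^{-1/2}$. After averaging over $j$, the constant part gives $-\im(G^2/(nm_*))$. Since $\partial_wG=G^2/n$, this is the derivative of $P$ in the direction $-1/m_*$. By the derivative estimates for harmonic functions, these terms and the term $T=\emptyset$ add up to $\Psi_{l,t}(\mathbf w-1/m_*)+O(K^{-2}\cN_l)$.

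\emph{The form of the other terms.} Write out the imaginary parts. Each factor in $T$ becomes a coefficient times two \emph{legs} of the form $\zeta^TG^\sigma e_j$ or $\zeta'^TG^\sigma e_j$. The coefficient is $\prec K^{-1/2}$ if $|T|=1$, and $\prec1$ otherwise.

Put $w_*=\ii N^{1/4}$, and replace $G(w)$ in every leg by $\hat G(w)=G(w)-G(w_*)$. By (\ref{test}) the error is $\prec N^{-1/8}$. Now $G(v)^2/n=(\im v)^{-1}P(v)^{1/2}B_vP(v)^{1/2}$ with $\|B_v\|\le1$. Integrating along the segment from $w_*$ to $w$, which lies in $\Omega_{h+2}(t)$, we obtain
\begin{equation}\label{repr}
\hat G(w)=\int P(v)^{1/2}B_vP(v)^{1/2}\,d\lambda(v),\qquad|\lambda|\le C\log N,
\end{equation}
where $|\lambda|$ is the total variation of the complex measure $\lambda$. So each leg is an integral of terms $(B_v^TP(v)^{1/2}\zeta)^T\phi_j(v)$, or their analogues with $\bar B_v$ or $\zeta'$, where $\phi_j(v)=P(v)^{1/2}e_j$.

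Suppose that $a$ legs contain $\zeta$ and $b$ contain $\zeta'$, so that $a+b=2|T|$. Suppose that $l'$ closed factors in $\zeta$ and $l''$ closed factors in $\zeta'$ lie outside $T$. Averaging over $\zeta$ produces a tensor $\cV_{l',t}$, with contractions $B_v$ and vectors $\phi_j(v)$ applied in $a$ of its slots. Averaging over $\zeta'$ produces $\cV_{l'',t}$ in the same way. The open factors outside $T$ pair the remaining slots of the two tensors.

For any tensor $\cV$,
\[
\E_j\big\|\cV[\phi_j(v_1),\dots,\phi_j(v_a)]\big\|^2\le\theta_a\|\cV\|^2,\qquad
\theta_a=\frac{\|P(v_1)\circ\dots\circ P(v_a)\|}{|S_t|},
\]
because the matrix in the numerator is the Gram matrix of the vectors $\bigotimes_k\phi_j(v_k)$. We have $\theta_0=1$ and $\theta_1\le C/K$. By (\ref{ll}), $\theta_a\prec K^{-a/2}+N^{-1}\prec K^{-a/2}$ for $a\le q$. By the Cauchy--Schwarz inequality, the term is
\[
\prec(\text{size of the coefficient})\cdot\sqrt{\theta_a\theta_b\,\cN_{l'}\cN_{l''}}.
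\]

If $T$ contains a closed factor, then $l'+l''<2l$ and this is $\prec K^{-1}\sqrt{\cN_{l'}\cN_{l''}}$. Otherwise $l'=l''=l$ and $a=b=|T|$. The bound is then $\prec K^{-3/2}\cN_l$, both for $|T|=1$ and for $|T|\ge3$.

\emph{Two open factors.} In the one remaining case we bound the coefficient by $O_\prec(1)$ and apply the Cauchy--Schwarz inequality before using (\ref{repr}). It suffices to estimate $\E\|W_j\|^2$, where $W_j$ is the $\zeta$-average with the two legs $\zeta^T\hat G^\sigma(w)e_j$ and $\zeta^T\hat G^{\sigma'}(w')e_j$. We split $\E_j\|W_j\|^2$ into the variance and $\|\E_jW_j\|^2$.

For the variance use (\ref{repr}), and let $v,v'$ be the two integration points, with $y=\im v\le y'=\im v'$. Both lie in a fixed cone, so $P(v)\le C(y'/y)P(v')$. Thus $\phi_j(v)=B\phi_j(v')$ with $\|B\|^2\le Cy'/y$. Centring in $j$ removes any multiple of $J$ from the Gram matrix. By the second bound in (\ref{ll}), the variance of $\cV[\phi_j(v),\phi_j(v')]$ is therefore
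\[
\le C\,\frac{y'}{y}\,\frac{\|P(v')\circ P(v')\|_J}{|S_t|}\|\cV\|^2\prec y^{-1}y'^{-1/4}\|\cV\|^2\prec K^{-5/4}\|\cV\|^2 .
\]
This contributes $K^{-5/4}\cN_l$.

In $\E_jW_j$ the two legs combine to $|S_t|^{-1}\zeta^T\hat G^\sigma(w)\hat G^{\sigma'}(w')\zeta$. We claim that each product $n^{-1}G^\sigma(v)G^{\sigma'}(v')$ with $v,v'\in\Omega_{h+2}(t)$ is an integral of $P$ over $\Omega_{h+3}(t)$, against a deterministic measure of total variation at most $C/K$. Indeed, $n^{-1}G(v)G(v')$ is the mean of $\partial_vG=2\ii\,\partial_vP$ over the segment from $v$ to $v'$. By harmonicity, $\partial_vP$ is such an integral over a circle of radius $\im v/10$. For the mixed product,
\[
n^{-1}G(v)\bar G(v')=\frac{v-v'}{v-\bar v'}\,n^{-1}G(v)G(v')+\frac{2\ii P(v')}{v-\bar v'} .
\]
This proves the claim. So $\E_jW_j$ is an integral of tensors $\cV_{l+1,t}$ with total weight at most $C/K$, and it contributes $K^{-2}\cN_{l+1}$.
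\end{proof}

\section{The local law}\label{secloc}

\subsection{Characteristics and the effect of one deletion}
We now start from the full matrix and delete the indices in uniformly random order. In this section $S_t$ is the set left after $t\le(1-p/2)N$ deletions, and $n_t=N-t$. Put $\tau=\Tr\cG(\omega)$ and
\[
z_t=\omega+t/\tau,\qquad m_t=\tau/n_t,\qquad K_t=N\im z_t,\qquad G_t=(A_{S_t}-z_t)^{-1}.
\]
Let $\omega$ range over a disc $|\omega-\omega_0|\le2r_0$ in $\C_+$. There $|\tau|$ and $\im\tau$ are of order $N$. So $K_t-K_{t+1}$ is of order one, and $\sum_{t'\le t}K_{t'}^{-a}\le CK_t^{1-a}$ for $a>1$, as long as $K_t\ge1$.

By (\ref{bulk}), $\mu$ is not a point mass. Hence $|\Tr\cG^2|\le(1-c)\Tr\cG\bar\cG$. The inequality $K_t\ge0$ is equivalent to $t\Tr\cG\bar\cG\le|\tau|^2$, so it implies
\begin{equation}\label{nondeg}
|\partial_\omega z_t|=|1-t\Tr\cG^2/\tau^2|\ge c .
\end{equation}
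For the same reason $\Phi(\omega)=\omega+(1-p)/m_\mu(\omega)$ has $\Phi'(\omega_0)\ne0$. We choose $r_0$ so small that $\Phi$ is injective on the disc.

Fix $\delta>0$ and let $\varphi=N^\epsilon$. The constants $C$ below do not depend on $\epsilon$, and we take $\epsilon$ so small that every power $\varphi^C$ that occurs is less than $N^{\delta/10}$. Define
\[
\cD_t=\{\omega\,;\,|\omega-\omega_0|\le r_0(2-t/N),\ K_t\ge N^\delta\},\qquad\Lambda_t=\varphi^2K_t^{-1/2},
\]
\[
U_t^\sigma=(G_t\circ G_t^\sigma)_\oo,\qquad \chi_t=\max_\sigma\|U_t^\sigma\|_J .
\]
The sets $\cD_t$ decrease with $t$.

\begin{proposition}\label{flow}
With overwhelming probability, for all $t$ and all $\omega\in\cD_t$,
\begin{equation}\label{boot}
\max_{i,k}|(G_t)_{ik}-m_t\delta_{ik}|\le\Lambda_t,\qquad \chi_t\le1+NK_t^{-5/4}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of theorem \ref{local}]
If $|n_t-n|\le N^{1/10}$, then $z_t\to\Phi$ uniformly on the disc. By Rouch\'e's theorem $z_t$ has an inverse $\omega_t(z)$ on a fixed neighbourhood of $E$, with $|\omega_t(z)-\omega_0|\le r_0$. The function $m_t(\omega_t(z))$ is Lipschitz in $(z,t/N)$. Let $m_*$ be its value at $z=E$, $t=N-n$. Then (\ref{ll}) follows from (\ref{boot}), since $\delta$ and $\epsilon$ are arbitrary and $P\circ P=\frac12(G\circ\bar G-\re G\circ G)$.
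\end{proof}

To describe one step we drop the index $t$. Let $D$ be the diagonal part of $G$, let $j$ be the next index deleted, and put $g=G_\oo e_j$. For a matrix $M$ write
\[
|M|_i=\Big(N^{-1}\sum_{k\ne i}|M_{ik}|^2\Big)^{1/2}.
\]
When (\ref{boot}) holds, the Ward identity $\|Ge_i\|^2=\im G_{ii}/\im z$ gives
\begin{equation}\label{ward}
\|Ge_i\|^2\le CN/K,\qquad|G|_i\le CK^{-1/2},\qquad\|G_\oo\|+\|U^\sigma\|\le CN/K .
\end{equation}

\begin{lemma}\label{onestep}
Suppose that {\rm(\ref{boot})} holds at time $t$, at a point $\omega\in\cD_{t+1}$. Then $G_{t+1}$ is the restriction to $S_{t+1}$ of $G+Y$, where $Y$ is a symmetric matrix on $S_t$ with
\begin{equation}\label{Y1}
Y=-gg^T/m+Z,\qquad|Z_{ik}|\le C/K,\qquad|Z|_i\le\varphi^CK^{-3/2}.
\end{equation}
Up to an error $O(K^{-2})$ in each entry,
\begin{equation}\label{Y2}
\E_jY=\tau^{-1}(DG_\oo+G_\oo D+D^2)+n_t^{-1}G_\oo(m^{-1}-D^{-1})G_\oo .
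\end{equation}
In particular, $|\E_jY-2G/n_t|_i\le\varphi^CK^{-2}$.
\end{lemma}

\begin{proof}
Let $\tilde G=(A_{S_t}-z_{t+1})^{-1}$ and $\tilde g=\tilde G_\oo e_j$. By the Schur complement formula we may take $Y=\tilde G-G-\tilde g\tilde g^T/\tilde G_{jj}$. We have
\[
\tilde G-G=\tau^{-1}G\tilde G=\tau^{-1}G^2+\tau^{-2}G^2\tilde G,\qquad\|\tau^{-1}\tilde G\|\le C/K .
\]
By (\ref{ward}), the entries of $\tilde G-G$ are $O(1/K)$, its columns have norm at most $CK^{-1}(N/K)^{1/2}$, and the entries of $\tau^{-2}G^2\tilde G$ are $O(K^{-2})$. Together with $|g_i|\le\Lambda$ and $|G_{jj}-m|\le\Lambda$, this gives (\ref{Y1}).

The same bounds show that $\E_j[\tilde g\tilde g^T/\tilde G_{jj}]$ differs by $O(K^{-2})$ in each entry from $\E_j[gg^T/G_{jj}]=n_t^{-1}G_\oo D^{-1}G_\oo$. Expanding $G^2=(G_\oo+D)^2$ and using $\tau=n_tm$ gives (\ref{Y2}). For the last claim, the second term of (\ref{Y2}) has $|\cdot|_i\le CN^{-1}\|G_\oo\|\Lambda|G|_i$, and the first differs from $2G/n_t$ by at most $CN^{-1}\Lambda|G|_i$ in this seminorm.
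\end{proof}

\subsection{Proof of the proposition}
We use two standard inequalities, see \cite{Fr} and \cite{Tr}.
\begin{itemize}
\item (Freedman) Let a scalar martingale start at zero and have increments at most $b$. The probability that it exceeds $x$ in modulus, with predictable variation at most $v$, is at most $4\exp(-cx^2/(v+bx))$.
\item (Matrix Azuma) Let an $N\times N$ matrix martingale start at zero and have increments of norm at most $b_t$. Its norm exceeds $x$ with probability at most $2N\exp(-cx^2/\sum b_t^2)$.
\end{itemize}

Let $t_*$ be the first time at which (\ref{boot}) fails somewhere in $\cD_t$. By (H1) and (H2), $t_*>0$. Fix $t$ and $\omega\in\cD_t$. We show that, with overwhelming probability on $\{t\le t_*\}$, the bounds (\ref{boot}) hold at $(t,\omega)$ with their right sides halved. All the quantities are Lipschitz in $\omega$ with polynomial constants. A union bound over $t$ and over a net in $\cD_t$ then proves the proposition.

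All martingales below are stopped at $t_*$. Unindexed quantities refer to a time $t'<t$, at which (\ref{boot}) holds. The estimates that we derive also hold with $t$ replaced by any earlier time, and
\begin{equation}\label{gron}
\sum_{t'<t}\frac{1+\chi_{t'}}{N}\le C .
\end{equation}
So by Gronwall's inequality, linear terms with coefficient $C(1+\chi)/N$ cost only a constant factor.

\emph{Step 1: row sums.} We claim that $U^\sigma\mathbf 1=b\mathbf 1+e$, where
\begin{equation}\label{rows}
\|e\|_\infty\le\frac{C\Lambda N}{t-t'},\qquad\text{and }|b|\le C\text{ when }G^\sigma=G .
\end{equation}
We have $(U^\sigma\mathbf1)_i=(GG^\sigma)_{ii}-G_{ii}G^\sigma_{ii}$. For $G^\sigma=\bar G$ the claim follows from the Ward identity, because $K\ge c(t-t')$. For $G^\sigma=G$, note that the disc of radius $c(t-t')/N$ around $\omega$ lies in $\cD_{t'}$, and that $K$ changes there by a bounded factor. Cauchy's estimate for $G_{ii}-m$ gives $(G^2)_{ii}\,\partial_\omega z=\partial_\omega m+O(\Lambda N/(t-t'))$. Now use (\ref{nondeg}).

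Write $U=U^\sigma=aJ+\mathcal E$ with $\|\mathcal E\|=\|U\|_J$. Then $|a|n_{t'}\le2\|U\|\le CN/K$. Modulo multiples of $J$ we have $U^2\equiv a(\mathbf1e^T+e\mathbf1^T)+\mathcal E^2$. Therefore
\begin{equation}\label{square}
\|U^2\|_J\le\chi^2+\frac{C\Lambda N^2}{K(t-t')},\qquad
\|(G\circ G)_\oo\|\le C\Big(1+\chi+\frac{\Lambda N}{t-t'}\Big).
\end{equation}

\emph{Step 2: the bound on $\chi_t$.} The matrix $U_t^\sigma$ is the restriction to $S_t$ of $U^\sigma_0+\sum_{t'<t}\Delta_{t'}$, where
\[
\Delta=(Y\circ G^\sigma+G\circ Y^\sigma+Y\circ Y^\sigma)_\oo .
\]
Restriction does not increase $\|\cdot\|_J$. For symmetric $M,M'$, bounding row sums gives $\|(M\circ M')_\oo\|\le N\max_i|M|_i\max_i|M'|_i$. Also $gg^T\circ G_\oo^\sigma=\diag(g)\,G_\oo^\sigma\diag(g)$ has norm at most $C\Lambda^2N/K$. By lemma \ref{onestep}, $\|\Delta\|\le\varphi^CNK^{-2}$ and
\[
\Big\|\E_j\Delta-\frac4{n_{t'}}U-\frac{U^2}{n_{t'}mm^\sigma}\Big\|\le\varphi^CNK^{-5/2}.
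\]
The diagonal of $U^2/n_{t'}$, which is $O(\Lambda^4)$, has been put into the error. By the matrix Azuma inequality and (\ref{square}),
\[
\chi_t\le \chi_0+\varphi^CNK_t^{-3/2}+\frac CN\sum_{t'<t}(1+\chi_{t'})\chi_{t'} .
\]
Since $\chi_0\to0$ by (H2), we get from (\ref{gron}) that $\chi_t\le\frac12(1+NK_t^{-5/4})$.

\emph{Step 3: fourth moments of the rows.} Let $u_i=N^{-1}\sum_{k\ne i}|G_{ik}|^4$. As long as $i$ is not deleted, $u_i$ increases in one step by at most
\[
\Delta_i=N^{-1}\sum_{k\ne i}\big(|G_{ik}+Y_{ik}|^4-|G_{ik}|^4\big).
\]
Put $f_k=|G_{ik}|^2\bar G_{ik}$ for $k\ne i$, and $f_i=0$. By (\ref{Y1}),
\[
\Delta_i=-4\re\frac{g_i\,f^Tg}{Nm}+O(\varphi^CK^{-3}).
\]
Thus $|\Delta_i|\le\varphi^CK^{-5/2}$. Moreover $\E_j|f^Tg|^2=\|G_\oo f\|^2/n_{t'}\le CN^2K^{-2}\Lambda^6$, so $\E_j\Delta_i^2\le\varphi^CK^{-6}$. By Freedman's inequality the martingale part of $\sum\Delta_i$ is at most $\varphi^CK_t^{-5/2}$.

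For the drift, expand $\Delta_i$ to second order in $Y$. With $U=(G\circ\bar G)_\oo$, lemma \ref{onestep} gives
\[
\E_j\Delta_i\le\frac{Cu_i}N+\frac{C(U^3)_{ii}}{N^2}+\varphi^CK^{-7/2}.
\]
Writing $U=aJ+\mathcal E$ as in step 1,
\[
(U^3)_{ii}\le|a|\,\|Ue_i\|_1^2+\chi\|Ue_i\|^2\le CN^2K^{-3}+\chi Nu_i .
\]
Initially $u_i\le\varphi^{1/2}N^{-2}$ by (H1). Hence (\ref{gron}) gives
\begin{equation}\label{four}
u_i\le\varphi K^{-2}\qquad\text{at all times up to }t .
\end{equation}

\emph{Step 4: the entries.} By (\ref{Y1}) and (\ref{four}), $|Y_{ik}|\le\varphi^C/K$ and $\E_j|Y_{ik}|^2\le C\sqrt{u_iu_k}+CK^{-2}\le C\varphi K^{-2}$. By Freedman's inequality the martingale part of each entry is at most $\varphi K_t^{-1/2}$. Note that $m_{t'+1}-m_{t'}=m/n_{t'}+O(N^{-2})$. So (H1) and (\ref{Y2}) give, for $i,k\in S_t$,
\begin{align}\label{entry}
|(G_t-m_t)_{ik}|&\le C\varphi K_t^{-1/2}\notag\\
&\quad+\frac CN\sum_{t'<t}\Big(|(G-m)_{ik}|+\big|\big(G_\oo(m^{-1}-D^{-1})G_\oo\big)_{ik}\big|\Big).
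\end{align}
Let $d^2=N^{-1}\sum_i|G_{ii}-m|^2$. For $i=k$ the last term is the $i$th coordinate of $(G\circ G)_\oo$ applied to the vector $(m^{-1}-G_{jj}^{-1})_j$. Take the Euclidean norm in $i$ and use (\ref{square}). Since $d\le\Lambda$, the term with $1/(t-t')$ contributes at most $C\sum\Lambda^2/(t-t')\le\varphi^C/K_t$. By (\ref{gron}) we obtain $d_t\le C\varphi K_t^{-1/2}$.

For general $i,k$, H\"older's inequality and (\ref{four}) now bound the last term in (\ref{entry}) by $CN(u_iu_k)^{1/4}d\le CN\varphi^{3/2}K^{-3/2}$. One more use of Gronwall's inequality gives
\[
|(G_t-m_t)_{ik}|\le C\varphi^{3/2}K_t^{-1/2}\le\Lambda_t/2 .
\]
This completes the proof of proposition \ref{flow}. \qed

\section{Applications}\label{appl}
When $A$ is random and independent of $S$, it is enough to check the hypotheses in probability. Every subsequence then has a further subsequence along which they hold almost surely. We apply theorem \ref{main} conditionally on $A$ and use bounded convergence.

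\subsection{Paley graphs, frames and Hadamard matrices}
\begin{proof}[Proof of theorem \ref{struct}]
In case (i), let $W=(2B+I-J)/\sqrt N$. Its entries are Legendre symbols divided by $\sqrt N$, and it satisfies $W\mathbf1=0$ and $W^2=I-J/N$. Hence
\[
\cG(\omega)=\frac{W+\omega}{1-\omega^2}+c_N(\omega)\frac JN,
\]
with $c_N$ locally bounded. This gives (H1). The entries of $(\cG\circ\cG^\sigma)_\oo$ off the diagonal equal a constant of order $1/N$ plus $O(N^{-3/2})$, which gives (H2). Here $m_\mu(\omega)=\omega/(1-\omega^2)$, and (\ref{bulk}) reads $E=p\omega_0+(1-p)/\omega_0$. Solving it gives the stated range of $E$ and the density.

In cases (ii) and (iii), $A$ is an orthogonal projection, so
\[
\cG(\omega)=-\frac1\omega+\frac{A}{\omega(1-\omega)} .
\]
It is therefore enough to check that the diagonal of $A$ is constant and tends to $\theta$, that $A_{ik}\prec N^{-1/2}$ for $i\ne k$, and that $\|(A\circ A)_\oo\|_J\to0$. For an equiangular tight frame this is immediate, since the numbers $A_{ik}^2$, $i\ne k$, are equal and of order $1/N$.

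In case (iii), let $o_a$ be the rows of the Hadamard matrix divided by $\sqrt N$. Then $A-\theta I=\sum_a\varepsilon_ao_ao_a^T$, where the $\varepsilon_a$ are independent and centred, with $|\varepsilon_a|\le1$. The diagonal is constant, and all entries of this sum are $\prec N^{-1/2}$ by Hoeffding's inequality. Its entrywise square is
\[
N^{-2}\sum_a\varepsilon_a^2\,J+2\sum_a\varepsilon_a\diag(o_a)\Big(\sum_{b<a}\varepsilon_bo_bo_b^T\Big)\diag(o_a).
\]
The second sum is a martingale with increments of norm at most $1/N$. Its norm is $\prec N^{-1/2}$ by the matrix Azuma inequality.

In both cases $\mu=\theta\delta_1+(1-\theta)\delta_0$, and (\ref{bulk}) becomes
\[
p\omega_0^2-(E+p-\theta)\omega_0+E(1-\theta)=0 .
\]
The discriminant is $(E-E_-)(E-E_+)$, and $m_\mu(\omega_0)=(1-p)/(E-\omega_0)$ gives the stated density.
\end{proof}

\subsection{Sample covariance matrices}
\begin{proof}[Proof of theorem \ref{cov}]
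Take $N=2n$ independent copies of $x$, and let $A=(x_i^Tx_k/d)_{i,k\le N}$. The non-zero eigenvalues of $A_S$ have the same law as the non-zero $\lambda_a$. Since $E>0$, the zero eigenvalues play no role. By (\ref{Q}), $\|A\|\le\Tr A\prec N$.

By \cite{BZ}, the empirical spectral measure of $A$ converges to a measure $\mu$ for which $m_\mu(\omega)$ is the unique solution in $\C_+$ of
\[
\omega=-\frac1{m_\mu}+\int\frac{t\,dH(t)}{1+2\kappa tm_\mu} .
\]
If $m$ solves (\ref{MP}) and $\omega_0=E-1/m$, then $m_\mu(\omega_0)=m/2$. So (\ref{bulk}) holds with $p=1/2$ and $\rho=\im m/\pi$. It remains to check (H1) and (H2).

For a set $T$ of at most four indices let $R_T=(d^{-1}\sum_{l\notin T}x_lx_l^T-\omega)^{-1}$, and let $R=R_\emptyset$. The inverse of the $T\times T$ block of $\cG$ has entries $-\omega(\delta_{ik}+x_i^TR_Tx_k/d)$. The number
\[
\mathsf g=-\big(\omega+\omega\Tr\Sigma R/d\big)^{-1}
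\]
is bounded above and below in modulus. Replacing $R$ by $R_T$ changes $\Tr\Sigma R$ and $\Tr\Sigma R\Sigma R^\sigma$ by $O(1)$. Condition (\ref{Q}), applied also to matrices of rank one, gives $x_i^TR_Tx_k-\delta_{ik}\Tr\Sigma R_T\prec d^{1/2}$ for $i,k\in T$. Hence, for distinct $i,k\in T$,
\begin{equation}\label{gram}
\cG_{ii}=\mathsf g+O_\prec(N^{-1/2}),\qquad\cG_{ik}=\omega\mathsf g^2\,x_i^TR_Tx_k/d+O_\prec(N^{-1}).
\end{equation}
With a net in $\omega$, this proves (H1).

For (H2), put $c=\omega\mathsf g^2(\omega\mathsf g^2)^\sigma$ and
\[
M=c^{-1}(\cG\circ\cG^\sigma)_\oo-d^{-2}(\Tr\Sigma R\Sigma R^\sigma)J_\oo .
\]
By (\ref{gram}), $M_{ik}=d^{-1}\mathsf k_T(x_i,x_k)+O_\prec(N^{-3/2})$ for distinct $i,k\in T$, where
\[
\mathsf k_T(x,y)=d^{-1}\big[(x^TR_Ty)(x^TR_T^\sigma y)-\Tr\Sigma R_T\Sigma R_T^\sigma\big].
\]
With $R_T$ fixed, regard $\mathsf k_T$ as an integral operator on $L^2$ of the law of $x$. Its Hilbert--Schmidt norm is $\prec1$. If $\E|f(x)|^2\le1$, then (\ref{Q}) and duality give
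\[
\E[f(x)xx^T]=(\E f)\Sigma+B_f,\qquad\|B_f\|_{\rm HS}\prec1 .
\]
When $\mathsf k_T$ is tested against two such functions, the term containing $\Sigma$ twice cancels. The other terms are $\prec d^{-1}\|\Sigma\|_{\rm HS}+d^{-1}$. So the operator norm of $\mathsf k_T$ is $\prec d^{-1/2}$, and $\Tr(\mathsf k_T\mathsf k_T^*)^2\prec d^{-1}$.

Now expand $\E\Tr(MM^*)^2$ as a sum over four indices. Terms with a repeated index contribute $O_\prec(N^{-1})$ in total. For four distinct indices, take $T$ to be this set and condition on $R_T$. The term equals $d^{-4}(\E\Tr(\mathsf k_T\mathsf k_T^*)^2+O_\prec(N^{-1/2}))$. Thus $\E\|M\|^4\prec N^{-1/2}$, which proves (H2) at each fixed $\omega$. The map $\omega\mapsto(\cG\circ\cG^\sigma)_\oo$ is locally Lipschitz in operator norm, uniformly in $N$. The convergence is therefore uniform on compact sets.
\end{proof}

\begin{thebibliography}{FMPW}

\bibitem[Ag]{Ag} A. Aggarwal, \emph{Bulk universality for generalized Wigner matrices with few moments}, Probab. Theory Related Fields \textbf{173} (2019).

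\bibitem[AF]{AF} G. W. Anderson, B. Farrell, \emph{Asymptotically liberating sequences of random unitary matrices}, Adv. Math. \textbf{255} (2014).

\bibitem[BZ]{BZ} Z. Bai, W. Zhou, \emph{Large sample covariance matrices without independence structures in columns}, Statist. Sinica \textbf{18} (2008).

\bibitem[BH]{BH} P. Bourgade, J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.

\bibitem[BY]{BY} P. Bourgade, H.-T. Yau, \emph{The eigenvector moment flow and local quantum unique ergodicity}, Comm. Math. Phys. \textbf{350} (2017).

\bibitem[EKS]{EKS} L. Erd\H{o}s, T. Kr\"uger, D. Schr\"oder, \emph{Random matrices with slow correlation decay}, Forum Math. Sigma \textbf{7} (2019).

\bibitem[ESY]{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau, \emph{Universality of random matrices and local relaxation flow}, Invent. Math. \textbf{185} (2011).

\bibitem[FMPW]{FMPW} Z. Fan, R. Ma, E. Paquette, Z. Wang, \emph{Anisotropic local law for non-separable sample covariance matrices}, preprint (2026).

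\bibitem[Fr]{Fr} D. A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. \textbf{3} (1975).

\bibitem[HZG]{HZG} M. Haikin, R. Zamir, M. Gavish, \emph{Random subsets of structured deterministic frames have MANOVA spectra}, Proc. Natl. Acad. Sci. USA \textbf{114} (2017).

\bibitem[HHW]{HHW} Y. He, J. Huang, X. Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.

\bibitem[HK]{HK} J. Henheik, A. Knowles, \emph{Bernoulli flow for Erd\H{o}s--R\'enyi graphs}, arXiv:2609.15566.

\bibitem[HL]{HL} J. Huang, B. Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields \textbf{175} (2019).

\bibitem[Jo]{Jo} K. Johansson, \emph{Universality for certain Hermitian Wigner matrices under weak moment conditions}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{48} (2012).

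\bibitem[Kl]{Kl} B. Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023).

\bibitem[Ku]{Ku} D. Kunisky, \emph{Generic MANOVA limit theorems for products of projections}, preprint (2023).

\bibitem[LSY]{LSY} B. Landon, P. Sosoe, H.-T. Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019).

\bibitem[LY]{LY} J. O. Lee, J. Yin, \emph{A necessary and sufficient condition for edge universality of Wigner matrices}, Duke Math. J. \textbf{163} (2014).

\bibitem[MMP]{MMP} M. Magsino, D. G. Mixon, H. Parshall, \emph{Kesten--McKay law for random subensembles of Paley equiangular tight frames}, Constr. Approx. \textbf{53} (2021).

\bibitem[NV]{NV} J. Najnudel, B. Vir\'ag, \emph{The bead process for beta ensembles}, Probab. Theory Related Fields \textbf{179} (2021).

\bibitem[NS]{NS} A. Nica, R. Speicher, \emph{On the multiplication of free $N$-tuples of noncommutative random variables}, Amer. J. Math. \textbf{118} (1996).

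\bibitem[OA]{OA} OpenAI, \emph{GOE bulk universality for fixed-degree random regular graphs}, preprint (2026), github.com/openai/math.

\bibitem[PY]{PY} N. S. Pillai, J. Yin, \emph{Universality of covariance matrices}, Ann. Appl. Probab. \textbf{24} (2014).

\bibitem[SW]{SW} P. von Soosten, S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. \textbf{24} (2019).

\bibitem[TV]{TV} T. Tao, V. Vu, \emph{Random matrices: universality of local eigenvalue statistics}, Acta Math. \textbf{206} (2011).

\bibitem[Tr]{Tr} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012).

\end{thebibliography}

\end{document}
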